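\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\numberwithin{equation}{section}

\def\cA{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\cV{{\mathcal V}}
\def\bW{{\mathbf W}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\Och{\Omega^{\text{ch}}}
\def\db{\bar\partial}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\pagestyle{plain}

\title{the homotopy type of the chiral de Rham complex on hyperk\"ahler and Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The derived global sections of the chiral de Rham complex on a complex manifold $X$ form a differential graded vertex algebra. We prove that it is formal whenever $X$ is a compact hyperk\"ahler manifold. In contrast, it is never formal when $X$ is a Calabi-Yau manifold of dimension at least three with big monodromy, and for such a threefold it determines the rational Hodge structure on $H^3(X)$. Two smooth quintic threefolds give quasi-isomorphic vertex algebras if and only if they are isomorphic.
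\end{abstract}

\maketitle

\section{Introduction}

The chiral de Rham complex $\Och_X$ of Malikov, Schechtman and Vaintrob \cite{MSV} enlarges the holomorphic differential forms on a complex manifold $X$ to a sheaf of vertex algebras. When $X$ has trivial canonical bundle, its cohomology describes the half-twisted sigma model at infinite volume \cite{Kap}. Song \cite{SI} showed that on a Kummer surface the global sections form an $N=4$ superconformal algebra with $c=6$. The global sections on compact Ricci-flat K\"ahler manifolds were then found by Song \cite{SII} and by Linshaw and Song \cite{LS}. For K3 surfaces the characters of the higher cohomology groups were computed, and related to Mathieu moonshine, by Song \cite{SIII} and Wendland \cite{W}.

All of these results concern cohomology. The object behind them is the Dolbeault complex $\cA(X)$ of $\Och_X$, a differential graded vertex algebra which represents $R\Gamma(X,\Och_X)$. Its homotopy type records the higher operations of the half-twisted model, which are lost in cohomology. The weight zero part of $\cA(X)$ is the ordinary Dolbeault algebra. On a compact K\"ahler manifold this part is formal, that is, quasi-isomorphic to its cohomology, by the argument of Deligne, Griffiths, Morgan and Sullivan \cite{DGMS}. We ask whether the same holds for all of $\cA(X)$, and if not, how much of $X$ it remembers.

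The answer depends on the holonomy. Our main result is that $\cA(X)$ is \textsl{formal for every compact hyperk\"ahler manifold}; see Theorem \ref{thm.main}. The proof also shows that deformation equivalent irreducible hyperk\"ahler manifolds have the same homotopy type $\cA(X)$. For instance, every K3 surface has that of a Kummer surface. For holonomy $SU(N)$ with $N\geq3$ we find the opposite behavior. If the monodromy group of $X$ is big, then $\cA(X)$ is \textsl{not formal}, it determines $X$ up to finitely many choices in a complete family, and for $N=3$ it determines the Hodge structure $H^3(X,\Q)$; see Theorem \ref{thm.cy}. Together with the generic Torelli theorems of Voisin \cite{VoI,VoII}, this shows that \textsl{every} smooth quintic threefold, and every smooth Calabi-Yau hypersurface of large dimension, is determined among such hypersurfaces by the homotopy type of $\cA(X)$; see Corollary \ref{cor.torelli}. We do not decide formality for manifolds of holonomy $SU(N)$ that are rigid or have smaller monodromy.

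Formality is proved by applying the method of \cite{DGMS} twice. We start from the description in \cite{SII} of $\cA(X)$ as forms with values in a tensor bundle $\bW$, which is a chiral counterpart of a construction of Kapranov \cite{Kp}. In this description both the differential and the products have corrections of every order. On a hyperk\"ahler manifold, the second Dolbeault operator of Verbitsky \cite{VeI} is the zero mode of a field, and we show that on its cohomology only one correction survives, the one linear in the curvature. The resulting smaller vertex algebra has an action of $SL_2$ which mixes $\beta$ with the derivative of $\gamma$. This action produces another differential, and the symmetries of the curvature give a second set of K\"ahler identities. The closest precedent for this last step is the theorem of Beem and Garner \cite{BG}, who used an $SL_2$ doublet of differentials to prove formality for relative BRST complexes of graded-unitary vertex algebras. For the Calabi-Yau case we use the description of the period map by Fiorenza and Manetti \cite{FM}, followed by an algebraicity argument in the spirit of \cite{BT}.

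The paper is arranged as follows. Section \ref{sec.va} introduces differential graded vertex algebras and $\cA(X)$. In Section \ref{sec.kahler} we express the products and the differential of $\cA(X)$ through a K\"ahler metric. Section \ref{sec.hk} proves formality on hyperk\"ahler manifolds, and Section \ref{sec.cy} recovers the periods of a Calabi-Yau manifold from $\cA(X)$.

\section{Differential graded vertex algebras}\label{sec.va}

Vertex algebras are superalgebras over $\C$, as in \cite{Kac}. We write $a(z)=\sum a_{(m)}z^{-m-1}$ for the field of $a$, $T$ for the translation operator, and ${:}ab{:}=a_{(-1)}b$. The zero mode $a_{(0)}$ is a derivation of all the products, and $(Ta)_{(0)}=0$. Brackets of operators are supercommutators, and repeated indices are summed.

\subsection{Homotopy type}\label{sub.def}
In this paper a \textsl{dg vertex algebra} is a vertex algebra
$$A=\bigoplus A^q[k,p],\qquad q\geq0,\quad k\geq 0,\quad k+p\geq0,$$
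with an odd derivation $d:A^q[k,p]\to A^{q+1}[k,p]$ of square zero; compare \cite{CJL}. The integers $q,k,p$ are the degree, the conformal weight and the fermion number. We require that $A^q[k,p]$ has parity $q+p$, that $1\in A^0[0,0]$, and that
$$A^q[k,p]_{(m)}A^{q'}[k',p']\subset A^{q+q'}[k+k'-m-1,p+p'].$$
For the chiral de Rham complex, $k$ and $k+p$ are the conformal weights of the two topological twists. Morphisms preserve $d$ and the three gradings. We write $A\simeq A'$, and say that $A$ and $A'$ have the same \textsl{homotopy type}, if they are joined by a chain of quasi-isomorphisms of dg vertex algebras, in either direction. We call $A$ \textsl{formal} if $A\simeq (H(A),0)$.

Suppose that $\delta$ is a second differential of the same kind, with $[d,\delta]=0$. Then $\ker\delta$ is a dg vertex subalgebra, $\delta A$ is an ideal in it, and we have morphisms of dg vertex algebras
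\begin{equation}\label{eq.zig}
(A,d)\longleftarrow(\ker\delta,d)\longrightarrow (H(A,\delta),d).
\end{equation}
We will analyze them with the following form of the argument of \cite{DGMS}.

\begin{lemma}\label{lem.dd}
Let $C$ be a graded space with a positive definite Hermitian form. Let $d_1,d_2$ be anticommuting differentials on $C$ which have adjoints, and suppose that an operator $L$ satisfies
\begin{equation}\label{eq.kid}
[L,d_1^*]=d_2,\qquad [L,d_2^*]=-d_1.
\end{equation}
Put $\Delta=[d_1,d_1^*]$ and assume that $C=\ker\Delta\oplus\Delta C$. Then $\Delta=[d_2,d_2^*]$, the space $H(C,d_2)$ is identified with $\ker\Delta$, and $d_1$ acts on it by zero. Both maps
$$(C,d_1)\longleftarrow(\ker d_2,d_1)\longrightarrow(H(C,d_2),0)$$
are quasi-isomorphisms.
\end{lemma}

\begin{proof}
Taking the bracket of $L$ with $(d_1^*)^2=0$ gives $[d_2,d_1^*]=0$. Taking its bracket with $[d_1^*,d_2^*]=0$ gives $[d_2,d_2^*]=\Delta$. Thus $d_1,d_2$ and their adjoints commute with $\Delta$ and vanish on $\ker\Delta$. On $\Delta C$ the operator $\Delta$ is invertible, and $\Delta^{-1}d_j^*$ is a contracting homotopy for $d_j$. In particular $\ker d_2=\ker\Delta\oplus d_2C$. The homotopy $\Delta^{-1}d_1^*$ anticommutes with $d_2$, so it preserves $d_2C$. Hence $(d_2C,d_1)$ is acyclic, and all three complexes have cohomology $\ker\Delta$.
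\end{proof}

\subsection{Chiral de Rham complex}
Let $X$ be a complex manifold of dimension $N$, and let $\Omega^{p,q}$ be the sheaf of smooth $(p,q)$-forms. On a holomorphic chart $(U,\gamma^1,\dots,\gamma^N)$ we carry out the construction of \cite{MSV} with $\bar\gamma^j$ and $d\bar\gamma^j$ as parameters; see \cite{Ch,SII}. This gives a vertex algebra $\cA(U)$, generated by $f\in\Omega^{0,*}(U)$ and by $\beta_i,b_i,c^i$, with nontrivial OPEs
$$\beta_i(z)f(w)\sim\frac{(\partial f/\partial\gamma^i)(w)}{z-w},\qquad b_i(z)c^j(w)\sim\frac{\delta_i^j}{z-w},$$
and relations ${:}fg{:}=f\wedge g$ and $Tf={:}(\partial f/\partial \gamma^i)T\gamma^i{:}$. The pairs $[k,p]$ of $f,\beta_i,b_i,c^i$ are $[0,0]$, $[1,0]$, $[1,-1]$, $[0,1]$, and $q$ is the antiholomorphic degree. The operator $\db$ extends to the derivation which kills $\beta_i,b_i,c^i$. The coordinate changes of \cite{MSV} glue these algebras to a sheaf $\cA$, and $(\cA,\db)$ is an acyclic resolution of $\Och_X$ in each weight. For compact $X$ we obtain a dg vertex algebra $\cA(X)$ with
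$$H(\cA(X),\db)=H^*(X,\Och_X).$$

We identify $\cA^q[0,p]$ with $\Omega^{p,q}$ by $c^i=d\gamma^i$, and $\cA^q[1,-1]$ with $\Omega^{0,q}(T_X)$ by ${:}v^ib_i{:}=v^i\,\partial/\partial\gamma^i$. The odd derivation $Q=({:}\beta_ic^i{:})_{(0)}$ is globally defined \cite{MSV}. It satisfies $Q^2=0$, $[Q,\db]=0$ and $Qb_i=\beta_i$, and it equals $\partial$ in weight zero. For $v\in\cA^q[1,-1]$ put
\begin{equation}\label{eq.il}
i_v=v_{(0)},\qquad l_v=[i_v,Q]=(-1)^q(Qv)_{(0)}.
\end{equation}
These are derivations, and $i_v$ acts in weight zero as contraction with $v$. We have $[l_v,Q]=0$ and $[\db,l_v]=l_{\db v}$.

For smooth $(1,0)$ vector fields $u,v$ and a form $\phi$, Wick's theorem gives the following OPEs, as in \cite{LL}:
\begin{equation}\label{eq.ope}
\begin{gathered}
u(z)\phi(w)\sim\frac{(i_u\phi)(w)}{z-w},\qquad (Qu)(z)\phi(w)\sim\frac{(l_u\phi)(w)}{z-w},\qquad u(z)v(w)\sim0,\\
(Qu)(z)v(w)\sim\frac{[u,v](w)}{z-w},\qquad (Qu)(z)(Qv)(w)\sim\frac{(Q[u,v])(w)}{z-w}.
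\end{gathered}
\end{equation}
In the first four, further poles are excluded by the gradings. The fifth is obtained by applying $Q$ to the fourth.

\section{Chiral de Rham complex on K\"ahler manifolds}\label{sec.kahler}

The identification below and the expansion of $\db$ are due to Song \cite{SII}. We give proofs, since we need the precise shape of the higher terms.

\subsection{A bundle of vertex algebras}
Let $W$ be the free field algebra generated by even $\beta_i,\alpha^i$ and odd $b_i,c^i$, $1\leq i\leq N$, with
$$\beta_i(z)\alpha^j(w)\sim\frac{\delta_i^j}{(z-w)^2},\qquad b_i(z)c^j(w)\sim\frac{\delta_i^j}{z-w}.$$
It is graded by $[k,p]$ as above, with $\alpha^i\in W[1,0]$. We index modes by the amount by which they lower the weight, so that
$$\alpha^i(z)=\sum_{m\neq0}\alpha^i_mz^{-m-1},\qquad \beta_i(z)=\sum_{m\neq0}\beta_{i,m}z^{-m-1},$$
$$b_i(z)=\sum_m b_{i,m}z^{-m-1},\qquad c^i(z)=\sum_m c^i_mz^{-m}.$$
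Let
$$y^i(z)=-\sum_{m\neq0}\frac{\alpha^i_m}{m}z^{-m}$$
be the primitive of $\alpha^i(z)$ without constant term. There is one more grading on $W$, by the number $s$ of $\alpha$'s minus the number of $\beta$'s. The modes of $y^i$ raise $s$ by one and those of $\beta_i$ lower it by one. Each $W[k,p]$ is finite-dimensional. The group $GL_N$ acts on $W$, with $\beta_i,b_i$ transforming as vectors and $\alpha^i,c^i$ as covectors. Let $\bW$ be the associated bundle on $X$.

Now let $X$ be K\"ahler. Write $\nabla=\nabla'+\nabla''$ for the Levi-Civita connection on tensor bundles, split into types $(1,0)$ and $(0,1)$. Call a smooth local frame $e_1,\dots,e_N$ of $T_X$ \textsl{flat} if $\nabla'e_i=0$. The metric duals of the forms $d\bar\gamma^i$ are such a frame, and two flat frames differ by an antiholomorphic matrix. Since $\nabla$ has no torsion, $[e_i,e_j]=0$ and the dual coframe $\theta^i$ is $\partial$-closed. On a small open set $U$ we may therefore write $\theta^i=\partial x^i$ with smooth functions $x^i$. We let $e_i$ act on $\Omega^{0,*}(U)$ by differentiating the coefficients of the products of the $d\bar\gamma^j$. This action equals both $\nabla_{e_i}$ and $l_{e_i}$. For a sequence $I=(i_1,\dots,i_r)$ put $|I|=r$, $e_I=e_{i_1}\cdots e_{i_r}$ and $y^I=y^{i_1}\cdots y^{i_r}$.

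In this section and the next we replace the coordinate generators of $\cA(U)$ by
$$b_i=e_i,\qquad B_i=Qe_i,\qquad c^i=Qx^i,\qquad \alpha^i=Tx^i.$$
By \eqref{eq.ope} they have the OPEs of $W$, with $B_i$ in the role of $\beta_i$. Every $w\in W$ is obtained from $1$ by a unique polynomial in the creation operators $a_{(m)}$, $m<0$, of the generators. Let $\hat w$ be the corresponding operator on $\cA(U)$.

\begin{lemma}\label{lem.frame}
The maps $f\otimes w\mapsto(-1)^{|f||w|}\hat wf$ define an isomorphism of sheaves $\Omega^{0,*}(\bW)\cong\cA$. In a flat frame, $\alpha^i(z),b_i(z),c^i(z)$ act on the factor $W$, and
\begin{equation}\label{eq.fields}
B_i(z)=\beta_i(z)+z^{-1}e_i,\qquad f(z)=\sum_I\frac{1}{|I|!}(e_If)\,y^I(z).
\end{equation}
The products of $\cA$ are finite sums
\begin{equation}\label{eq.prod}
\phi_{(m)}\psi=\sum_{a,b\geq0}P^m_{a,b}(\nabla'^a\phi,\nabla'^b\psi),
\end{equation}
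where each $P^m_{a,b}$ is a parallel bilinear bundle map combined with the wedge product, and $P^m_{0,0}$ comes from the $m$-th product of $W$.
\end{lemma}

Here $\nabla'^a\phi$ is regarded as a $(0,*)$-form with values in $(T_X^*)^{\otimes a}\otimes\bW$. Its components in a flat frame are the $e_I\phi$ with $|I|=a$.

\begin{proof}
The operator $B_{i(0)}$ commutes with the creation operators and acts on $\Omega^{0,*}(U)$ as $e_i$, while $\alpha^i_{(0)}=0$. The remaining modes $a_{(m)}$, $m\geq0$, of the four families of generators kill $\Omega^{0,*}(U)$. Up to nonzero constants, they act as the partial derivatives with respect to the creation operators. Hence the map $\Omega^{0,*}(U)\otimes W\to\cA(U)$ is injective, and these four families of fields act on its image as stated.

For $f\in\Omega^{0,*}(U)$, the field $f(z)$ supercommutes with $\alpha^i,b_i,c^i$, and
$$[B_{i(m)},f(z)]=z^m(e_if)(z).$$
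For $g\in\Omega^{0,*}(U)$ we have $f(z)g={:}(e^{zT}f)g{:}$, with $Tf={:}(e_if)\alpha^i{:}$. These properties determine $f(z)$ on the image and show that it preserves the image. The series in \eqref{eq.fields} has the same commutators, because $[\beta_{i,m},y^j(z)]=\delta_i^jz^m$ for $m\ne0$. It has the same value on $g$ by Taylor's formula. This proves \eqref{eq.fields}. The elements $f,b_i,B_i,c^i$ generate $\cA(U)$, so the map is onto.

An antiholomorphic function is central and is killed by $T$ and $Q$. Thus under a change of flat frame the creation operators transform linearly, by the transition matrix. So the local isomorphisms glue.

Finally, the field of $\hat wf$ is an iterated Wick product of derivatives of the fields just described. Hence each product is a bidifferential operator in the $e_i$ with universal constant coefficients. These coefficients are $GL_N$-equivariant, because the formula is the same after a constant change of frame. The term without derivatives is the product of $W$.
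\end{proof}

\subsection{The differential}
Put
$$\mu^i=\db x^i,\qquad R^i_{jk}=e_je_k\mu^i\in\Omega^{0,1}(U).$$
Since $\db\theta^i=-\partial\mu^i=(e_j\mu^i)\wedge\theta^j$, we have
\begin{equation}\label{eq.conn}
\nabla e_j=\db e_j=-(e_j\mu^i)\,e_i.
\end{equation}
The curvature has type $(1,1)$, so its matrix is
\begin{equation}\label{eq.curv}
\Theta^i_j=-\theta^k\wedge R^i_{jk}.
\end{equation}
In particular $R$ is a global $(0,1)$-form with values in $\text{Sym}^2T_X^*\otimes T_X$.

\begin{lemma}\label{lem.D}
On $\Omega^{0,*}(\bW)$ the differential of $\cA$ is $\db=\sum_{r\geq0}D_r$, where $D_r$ raises $s$ by $r$. We have $D_0=\nabla''$ and
\begin{equation}\label{eq.D1}
D_1=R^i_{jk}\wedge\Res\,{:}\Big(\frac12y^jy^k\beta_i+y^kc^jb_i\Big){:}\,dz.
\end{equation}
For $r\geq2$ there are parallel bilinear maps $P_r,P_r'$ with
\begin{equation}\label{eq.Dr}
D_r\phi=P_r(\nabla'^{r-1}R,\phi)+P'_r(\nabla'^{r-2}R,\nabla'\phi).
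\end{equation}
\end{lemma}

\begin{proof}
For $v=v^ie_i\in\Omega^{0,1}(U,T_X)$ we have
$$-Qv={:}v^iB_i{:}+{:}\big((e_jv^i)\wedge c^j\big)b_i{:}.$$
Reordering these Wick products changes them by elements in the image of $T$. Therefore
\begin{equation}\label{eq.lv}
l_v=\Res\Big({:}B_i(z)v^i(z){:}+(e_jv^i)(z)\,{:}c^j(z)b_i(z){:}\Big)dz.
\end{equation}
Take $v=\mu=\mu^ie_i$. The derivation $\db-l_\mu$ kills $x^i$ and supercommutes with $T$ and $Q$, so it kills $\alpha^i$ and $c^i$. Applying it to $b_{j(0)}c^i=\delta^i_j$, we see that $(\db-l_\mu)b_j\in\Omega^{0,1}(U,T_X)$ has zero contraction with each $\theta^i$. So it also kills $b_j$ and $B_j=Qb_j$. It therefore acts only on the first factor of $\Omega^{0,*}(U)\otimes W$, by $f\mapsto\db f-\mu^i\wedge e_if$.

By \eqref{eq.fields} and \eqref{eq.lv}, the part of $l_\mu$ which raises $s$ by $r$ is
\begin{multline*}
\sum_{|I|=r}\frac{e_I\mu^i}{r!}\Res\Big(y^I\frac{dz}z\Big)e_i
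+\sum_{|I|=r+1}\frac{e_I\mu^i}{(r+1)!}\Res\,{:}y^I\beta_i{:}\,dz\\
+\sum_{|I|=r}\frac{e_Ie_j\mu^i}{r!}\Res\,{:}y^Ic^jb_i{:}\,dz.
\end{multline*}
For $r=-1$ only the middle sum occurs, and it is zero. For $r=0$ the first sum is $\mu^ie_i$. In the other two, the operators $\Res{:}(y^j\beta_i+c^jb_i){:}\,dz$ give the action of $\mathfrak{gl}_N$ on $W$, so these sums are the connection form \eqref{eq.conn} acting on $W$. Hence $D_0=\nabla''$. For $r=1$ the first sum vanishes, as $y^i$ has no constant term, and we get \eqref{eq.D1}. For $r\geq2$ we get \eqref{eq.Dr}.
\end{proof}

\section{Formality on hyperk\"ahler manifolds}\label{sec.hk}

In this section $X$ is compact hyperk\"ahler, that is, K\"ahler of dimension $N=2n$ with holonomy contained in
$$Sp(n)=\{g\in U(N)\mid g\epsilon g^t=\epsilon\}.$$
Here $\epsilon=(\epsilon_{ij})$ is a real skew-symmetric matrix with $\epsilon^2=-1$. By Yau's theorem, every compact K\"ahler manifold with a holomorphic symplectic form has such a metric. Frames belonging to the $Sp(n)$-structure will be called \textsl{adapted}.

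\subsection{A second differential}
In an adapted frame put $\eta^i=\epsilon_{ij}\bar\theta^j$. The tensor
$$\eta=\eta^ie_i\in\Omega^{0,1}(X,T_X)$$
does not depend on the adapted frame, and it is parallel. In particular $\db\eta=0$. So
$$\delta=l_\eta$$
is an odd derivation of $\cA(X)$ which anticommutes with $\db$.

In a flat frame we again write $\eta=\eta^ie_i$. The $\eta^i$ are then a frame for the $(0,1)$-forms, and $e_j\eta^i=0$. Formula \eqref{eq.lv} gives
\begin{equation}\label{eq.delta}
\delta=\eta^i\wedge\nabla_{e_i}.
\end{equation}
This expression is valid in every frame, and it defines an operator of square zero on $(0,*)$-forms with values in any tensor bundle. It obeys the Leibniz rule for parallel bilinear maps. On $\cA(X)$ it preserves $s$, so it anticommutes with each $D_r$. Let
$$E=H(\cA(X),\delta),$$
and let $d$ be the differential induced on this vertex algebra by $\db$.

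The space $W$ has a positive definite Hermitian form for which $1$ is a unit vector and
\begin{equation}\label{eq.herm}
\beta_{i,m}^*=\alpha^i_{-m},\qquad b_{i,m}^*=c^i_{-m}.
\end{equation}
The monomials in the creation operators are orthogonal for it. It is $U(N)$-invariant, so it gives a metric on $\bW$. We normalize the metric on forms so that the $\bar\theta^i$ of an adapted frame are orthonormal. Let $\cH\subset\Omega^{0,*}(X,\bW)$ be the space of $\nabla''$-harmonic forms and let $\Pi$ be the orthogonal projection onto it. Thus $\cH\cong H^*(X,\bW)$, and each $\cH[k,p]$ is finite-dimensional. Let $L$ be the wedge product with the parallel form which equals $\frac12\epsilon_{ij}\eta^i\wedge\eta^j$ in adapted frames.

\begin{prop}\label{prop.first}
The morphisms $(\cA(X),\db)\leftarrow(\ker\delta,\db)\to(E,d)$ are quasi-isomorphisms. The projection $\Pi$ commutes with $L$ and identifies $E$ with $\cH$, and $D_0$ acts on $E$ by zero.
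\end{prop}

\begin{proof}
We first recall the identities of Verbitsky \cite{VeI}. In an adapted frame let $\iota_k$ be the adjoint of $\eta^k\wedge$. Since $\bar\theta^k=\epsilon_{jk}\eta^j$, we have
\begin{equation}\label{eq.Liota}
[L,\iota_k]=\bar\theta^k\wedge.
\end{equation}
The adjoints of $\nabla''=\bar\theta^k\wedge\nabla_{\bar e_k}$ and of $\delta$ are
$$\nabla''^*=-\epsilon_{jk}\iota_j\nabla_{e_k},\qquad \delta^*=-\iota_k\nabla_{\bar e_k}.$$
Hence $[L,\nabla''^*]=\delta$ and $[L,\delta^*]=-\nabla''$. By Hodge theory, Lemma \ref{lem.dd} applies to $d_1=\nabla''$ and $d_2=\delta$ on the forms with fixed $k,p,s$. This identifies $E$ with $\cH$ and shows that $D_0$ acts on it by zero. Since $L$ commutes with $\nabla''$, its bracket with the Laplacian is $[\nabla'',\delta]=0$. So it commutes with $\Pi$.

Now fix $k$ and $p$. The three spaces $\cA(X)$, $\ker\delta$ and $E$ are graded by $s$, which takes finitely many values. The conditions $s\geq s_0$ define finite filtrations by subcomplexes. On the associated graded complexes the differential is $D_0$, and the two maps are the quasi-isomorphisms of Lemma \ref{lem.dd}. Hence the original maps are quasi-isomorphisms.
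\end{proof}

\begin{prop}\label{prop.E}
The products of $E$ are induced by the fibrewise products $P^m_{0,0}$, and $d$ is induced by $D_1$.
\end{prop}

\begin{proof}
Work in flat frames, and let $\iota_k$ be the contraction on $(0,*)$-forms with $\iota_k\eta^i=\delta_k^i$. Since $e_j\eta^i=0$, we have $[\delta,\iota_k]=e_k$. Let $\phi$ be a $\delta$-closed form on $X$ with values in a tensor bundle $F$. Then $e_k\phi=\delta(\iota_k\phi)$, and the $\iota_k\phi$ are the components of a global form with values in $T_X^*\otimes F$. So $\nabla'\phi$ is $\delta$-exact. By induction,
\begin{equation}\label{eq.exact}
\delta\phi=0\quad\Longrightarrow\quad\nabla'^a\phi\text{ is $\delta$-exact for all }a\geq1.
\end{equation}
By the Leibniz rule, if $\phi$ and $\psi$ are $\delta$-closed then all terms of \eqref{eq.prod} with $(a,b)\neq(0,0)$ are $\delta$-exact. This proves the first statement.

By \eqref{eq.conn}, the equation $\db\eta=0$ reads
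$$\db\eta^i+\eta^l\wedge e_l\mu^i=0.$$
The form $\eta^i$ has antiholomorphic coefficients, hence so does $\db\eta^i$. Applying $e_je_k$ gives $\delta R=0$. Now \eqref{eq.Dr} and \eqref{eq.exact} show that $D_r\phi$ is $\delta$-exact whenever $r\geq2$ and $\delta\phi=0$. Since $D_0$ also acts by zero, only $D_1$ remains.
\end{proof}

\subsection{An action of $SL_2$}
In $W$ put
$$a_+^i=\alpha^i,\qquad a_-^i=\epsilon_{ij}\beta_j,\qquad \tilde b^i=\epsilon_{ij}b_j.$$
Under $Sp(n)$ all three transform in the same way as $c^i$. For $\sigma,\tau\in\{+,-\}$ we have
$$a^i_\sigma(z)a^j_\tau(w)\sim\frac{\epsilon_{ij}\kappa_{\sigma\tau}}{(z-w)^2},$$
where $\kappa$ is skew-symmetric and $\kappa_{-+}=1$. So $SL_2(\C)$ acts on the vertex algebra $W$ through the index $\sigma$, fixing $b_i$ and $c^i$. This action preserves $[k,p]$ and commutes with $Sp(n)$. It therefore gives parallel automorphisms of $\bW$, which commute with $\delta$ and preserve the fibrewise products. By Proposition \ref{prop.E}, \textsl{$SL_2(\C)$ acts on $E$ by automorphisms of the vertex algebra}. We now determine how it moves $d$.

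In an adapted frame define $S$ by
\begin{equation}\label{eq.S}
\epsilon_{im}R^m_{jk}=S_{ijkl}\,\eta^l.
\end{equation}
The tensor $S$ is totally symmetric, and
\begin{equation}\label{eq.real}
\overline{S_{ijkl}}=\epsilon_{ii'}\epsilon_{jj'}\epsilon_{kk'}\epsilon_{ll'}S_{i'j'k'l'}.
\end{equation}
To check these standard facts, write $R^m_{jk}=r_{jkmp}\bar\theta^p$. The symmetries of a K\"ahler curvature tensor say that $r$ is symmetric in $j,k$ and in $m,p$, and that $\overline{r_{jkmp}}=r_{mpjk}$. Thus $S_{ijkl}=\epsilon_{im}\epsilon_{lp}r_{jkmp}$ is symmetric in $j,k$ and in $i,l$. It is symmetric in $i,j$ because $\Theta$ takes values in $\mathfrak{sp}(n)$. Substituting $r_{mpjk}=\epsilon_{jj'}\epsilon_{kk'}S_{j'mpk'}$ into $\overline{S_{ijkl}}=\epsilon_{im}\epsilon_{lp}r_{mpjk}$ gives \eqref{eq.real}.

Let $y^i_\sigma(z)$ be the primitive of $a^i_\sigma(z)$ without constant term, so that $y^i_+=y^i$ and $dy^i_\sigma=a^i_\sigma dz$. Let $\Phi^{ij}$ be the symmetrization in $i,j$ of
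$$\frac13\big(y_+^j\,dy_-^i-y_-^j\,dy_+^i\big)+c^j\tilde b^i\,dz.$$
This expression is $SL_2$-invariant. Define operators of order zero on $\Omega^{0,*}(X,\bW)$ by
\begin{equation}\label{eq.K}
K_\pm=S_{ijkl}\,\eta^l\wedge\Res\,{:}y^k_\pm\Phi^{ij}{:}.
\end{equation}
Under conjugation by $SL_2(\C)$, the pair $K_+,K_-$ transforms as the basis of the standard representation.

\begin{lemma}\label{lem.K}
We have $K_+=D_1$, $[L,K_+^*]=K_-$ and $[L,K_-^*]=-K_+$.
\end{lemma}

\begin{proof}
All products of fields below are normally ordered, so their factors supercommute. Formula \eqref{eq.D1} is tensorial and may be read in an adapted frame. Since $\beta_m=\epsilon_{im}a^i_-$ and $b_m=\epsilon_{im}\tilde b^i$, it becomes
$$D_1=S_{ijkl}\,\eta^l\wedge\Res\Big(\frac12y_+^jy_+^k\,dy_-^i+y_+^kc^j\tilde b^i\,dz\Big).$$
By the symmetry of $S$ and integration by parts,
$$S_{ijkl}\Res\big(y_+^ky_-^j\,dy_+^i\big)=-\frac12S_{ijkl}\Res\big(y_+^jy_+^k\,dy_-^i\big).$$
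As $\frac13(1+\frac12)=\frac12$, we get $K_+=D_1$.

For a series $F=\sum F_mz^m$ of operators on $W$, put
$$F^*=\sum F_m^*z^{-m},\qquad (F\,dz/z)^*=-F^*\,dz/z.$$
Then $(dF)^*=d(F^*)$, and $(\Res\xi)^*=-\Res(\xi^*)$ for a one-form $\xi$. Taking adjoints exchanges creation and annihilation operators and reverses their order, so it respects normal ordering. From \eqref{eq.herm} we find
$$(y_+^k)^*=\epsilon_{kk'}y_-^{k'},\qquad (y_-^k)^*=-\epsilon_{kk'}y_+^{k'},\qquad (c^jb_m\,dz)^*=-c^mb_j\,dz.$$
It follows that
\begin{align*}
\big(y_+^j\,dy_-^i-y_-^j\,dy_+^i\big)^*&=\epsilon_{ii'}\epsilon_{jj'}\big(y_+^{j'}dy_-^{i'}-y_-^{j'}dy_+^{i'}\big),\\
\big(c^j\tilde b^i\,dz\big)^*&=\epsilon_{ii'}\epsilon_{jj'}\,c^{i'}\tilde b^{j'}dz.
\end{align*}
Hence $(\Phi^{ij})^*=\epsilon_{ii'}\epsilon_{jj'}\Phi^{i'j'}$. Using \eqref{eq.real} we obtain
$$K_\pm^*=\mp S_{ijkl}\,\epsilon_{ml}\,\iota_m\Res\big(y^k_\mp\Phi^{ij}\big).$$
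By \eqref{eq.Liota}, $[L,\epsilon_{ml}\iota_m]=\epsilon_{ml}\bar\theta^m\wedge=-\eta^l\wedge$. Therefore $[L,K_\pm^*]=\pm K_\mp$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm.main}
Let $X$ be a compact hyperk\"ahler manifold. Then the dg vertex algebra $\cA(X)$ is formal:
$$(\cA(X),\db)\simeq\big(H^*(X,\Och_X),0\big).$$
\end{thm}

\begin{proof}
Since $SL_2(\C)$ is transitive on $\C^2\setminus\{0\}$, each $u_+K_++u_-K_-$ with $(u_+,u_-)\neq0$ is conjugate under it to $K_+=D_1$. So $K_+$ and $K_-$ anticommute with $\delta$ and induce operators $d_+$ and $d_-$ on $E$. By Proposition \ref{prop.E}, $d_+=d$ is a derivation of square zero. The group $SL_2(\C)$ acts on $E$ by automorphisms, so every $u_+d_++u_-d_-$ is a derivation of square zero. In particular $d_-$ is one, and $[d_+,d_-]=0$.

Identify $E$ with $\cH$. Then $d_\pm=\Pi K_\pm$ and $d_\pm^*=\Pi K_\pm^*$. Since $L$ commutes with $\Pi$, Lemma \ref{lem.K} gives
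$$[L,d_+^*]=d_-,\qquad [L,d_-^*]=-d_+.$$
So Lemma \ref{lem.dd} applies to $d_+$ and $d_-$ on each finite-dimensional space $E[k,p]$. By that lemma and Proposition \ref{prop.first}, all four arrows in
$$(\cA(X),\db)\leftarrow(\ker\delta,\db)\to(E,d_+)\leftarrow(\ker d_-,d_+)\to(H(E,d_-),0)$$
are quasi-isomorphisms. They are morphisms of dg vertex algebras by \eqref{eq.zig}. The last term has zero differential, so it is isomorphic to $H^*(X,\Och_X)$.
\end{proof}

Recall that $X$ is \textsl{irreducible} if it is simply connected and its holonomy is all of $Sp(n)$.

\begin{cor}\label{cor.def}
If $X$ and $\tilde X$ are deformation equivalent irreducible hyperk\"ahler manifolds, then $\cA(X)\simeq\cA(\tilde X)$. In particular, this holds for any two K3 surfaces.
\end{cor}

\begin{proof}
Two such manifolds are joined by a finite chain of twistor families \cite{VeII}; see also \cite{Hu}. So we may assume that $X$ and $\tilde X$ are two complex structures of one hyperk\"ahler metric. We show that they have the same $(E,d)$.

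They share the principal $Sp(n)$-bundle and its connection. Their adapted coframes are related by
$$\tilde\theta^i=a\theta^i+b\eta^i,\qquad\tilde\eta^i=\bar a\eta^i-\bar b\theta^i,\qquad |a|^2+|b|^2=1,$$
with constants $a,b$. Identify their $\bW$-valued $(0,*)$-forms by $\eta^i\mapsto\tilde\eta^i$. This identification is a parallel isometry and preserves the fibrewise products. Write $\nabla=\theta^k\nabla^{(1)}_k+\eta^k\nabla^{(2)}_k$. Then $\delta=\eta^k\wedge\nabla^{(1)}_k$ and $\nabla''=\eta^k\wedge\nabla^{(2)}_k$. The corresponding operators for $\tilde X$ are therefore obtained from these by a constant invertible linear substitution. As $\cH$ is the common kernel of $\delta$, $\nabla''$ and their adjoints, it is the same for both manifolds.

By \eqref{eq.curv} and \eqref{eq.S}, $\epsilon_{im}\Theta^m_j=-S_{ijkl}\theta^k\wedge\eta^l$. Since $S$ is symmetric, this also equals $-S_{ijkl}\tilde\theta^k\wedge\tilde\eta^l$. So $S$ and $K_+$ are the same for both manifolds. Finally, the products on $\cH$ are $\Pi P^m_{0,0}$ and the differential is $\Pi K_+$.
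\end{proof}

\section{Periods of Calabi-Yau manifolds}\label{sec.cy}

In this section a \textsl{Calabi-Yau manifold} is a compact K\"ahler manifold $X$ of dimension $N\geq3$ with holonomy $SU(N)$. It is projective, and $H^0(X,T_X)=H^2(X,\mathcal O_X)=0$. Put $h=\dim H^1(X,T_X)=h^{N-1,1}(X)$.

A \textsl{complete family} is a smooth projective family of such manifolds, over a smooth connected quasi-projective variety $M$, whose Kodaira-Spencer map is an isomorphism at every point. By the Bogomolov-Tian-Todorov theorem and algebraization, $X$ is a fibre $X_m$ of a complete family. The local period map
$$(M,m)\to\PP\big(H^N(X,\C)\big),\qquad t\mapsto H^{N,0}(X_t),$$
is an embedding of germs. Its image is a smooth germ $Y_X$ of dimension $h$, which depends only on $X$.

\begin{prop}\label{prop.period}
Let $X$ and $X'$ be Calabi-Yau manifolds.
\begin{enumerate}
\item If $\cA(X)\simeq\cA(X')$, then $\dim X'=N$, and there is a linear isomorphism $g:H^N(X,\C)\to H^N(X',\C)$ with $gY_X=Y_{X'}$.
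\item If $\cA(X)$ is formal, then $Y_X$ lies in an algebraic variety of dimension $h$.
\end{enumerate}
\end{prop}

\begin{proof}
In coordinates in which the holomorphic volume form is standard, the elements ${:}\beta_ic^i{:}$ glue to a section $\chi\in H^0(X,\Och_X[1,1])$ with zero mode $Q$ \cite{MSV}. This section spans that space. Indeed, by Lemma \ref{lem.D} the dimension of the space is at most that of the holomorphic sections of
$$\bW[1,1]=(T_X\otimes T_X^*)\oplus(T_X^*\otimes T_X^*)\oplus T_X^*\oplus(T_X\otimes{\textstyle\bigwedge}^2T_X^*).$$
By the Bochner principle these sections are the $SU(N)$-invariants of a fibre, which form a line.

Let $A$ be a term in a chain of quasi-isomorphisms starting at $\cA(X)$. As $A$ has no negative degrees, $H^0(A)$ is a subalgebra of $A$. Transporting $\chi$ along the chain gives $\chi\in A^0[1,1]$ with $d\chi=0$ and $\chi_{(0)}\chi=0$. So $Q=\chi_{(0)}$ satisfies $Q^2=[d,Q]=0$, and it commutes with the maps in the chain. In case (1) we may assume that at $\cA(X')$ it is the usual $Q$, after applying the automorphism which multiplies fermion number $p$ by $\lambda^p$ for a suitable $\lambda$.

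Let $\mathfrak g=A[1,-1]$. For $u,v\in\mathfrak g$ define $i_u$ and $l_u$ by \eqref{eq.il}, and put $[u,v]=l_uv$. The product $u_{(0)}v$ lies in $A[1,-2]=0$. Hence
\begin{equation}\label{eq.cartan}
[i_u,i_v]=0,\qquad [l_u,i_v]=i_{[u,v]},\qquad [d,i_u]=i_{du}.
\end{equation}
Taking brackets with $Q$ gives $[l_u,l_v]=l_{[u,v]}$ and $[d,l_u]=l_{du}$. Let $u,v$ have degrees $q,q'$. The products $(Qv)_{(m)}u$ with $m\geq1$ vanish because of the gradings, so skew-symmetry gives
$$u_{(0)}Qv=-(-1)^{(q+1)q'}(Qv)_{(0)}u.$$
Substituting this into $Q(u_{(0)}v)=0$ yields $[u,v]=-(-1)^{qq'}[v,u]$. Thus $\mathfrak g$ is a dg Lie algebra.

We attach a period map to it as in \cite{FM}. Let $\Omega_A=\bigoplus_pA[0,p]$, with total degree $q+p$ and differential $d+Q$. Let $F$ be the subcomplex where $p\geq N$. Let $B$ be a local Artin $\C$-algebra with maximal ideal $\mathfrak m$, and let $\mu\in\mathfrak g^1\otimes\mathfrak m$ satisfy $d\mu+\frac12[\mu,\mu]=0$. By \eqref{eq.cartan},
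\begin{equation}\label{eq.conj}
e^{i_\mu}(d+Q)e^{-i_\mu}=d+Q+l_\mu-i_{d\mu+\frac12[\mu,\mu]}=d+Q+l_\mu.
\end{equation}
So $F_\mu=e^{-i_\mu}(F\otimes B)$ is a subcomplex of $\Omega_A\otimes B$. Let $\text{per}(\mu)$ be the image of $H^N(F_\mu)$ in $H^N(\Omega_A)\otimes B$.

This submodule depends only on the gauge class of $\mu$. To see this, let $u\in\mathfrak g^0\otimes\mathfrak m$, and let $\mu_t$ solve $\dot\mu_t=[u,\mu_t]-du$ with $\mu_0=\mu$. Then
$$e^{-i_{\mu_t}}e^{tl_u}=e^{t[d+Q,i_u]}e^{-i_\mu},$$
because by \eqref{eq.cartan} the derivative of each side is that side multiplied on the left by $l_u+i_{du}$. Here $e^{tl_u}$ preserves $F\otimes B$, and $e^{t[d+Q,i_u]}$ is a chain automorphism which is the identity on cohomology.

A quasi-isomorphism in our chain induces a bijection on gauge classes of Maurer-Cartan elements \cite[Theorem 2.4]{GM}. It induces quasi-isomorphisms on $\Omega_A$ and on $F$, as we see by filtering by $p$. It then does so on $F_\mu$, by \eqref{eq.conj} and the $\mathfrak m$-adic filtration. So the functor of gauge classes, together with the map $\text{per}$, is preserved along the chain.

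For $A=\cA(X)$, the algebra $\mathfrak g$ is the Kodaira-Spencer algebra $\Omega^{0,*}(X,T_X)$, and $\Omega_A$ is the de Rham complex. The functor is pro-represented by the completion of $M$ at $m$. The $(1,0)$-forms of the deformation defined by $\mu$ are spanned by $e^{-i_\mu}d\gamma^i=d\gamma^i-\mu^i$, and $\text{per}$ is the completion of the local period map \cite{FM}. In case (1) we obtain a linear isomorphism $g$ which identifies the formal completions of $Y_X$ and $Y_{X'}$. An analytic germ in projective space is determined by its completion, so $gY_X=Y_{X'}$.

In case (2) take $A=H^*(X,\Och_X)$. Then $d=0$, and $Q=0$ in weight zero because $X$ is K\"ahler. So $\text{per}(\mu)$ is generated by $e^{-i_\mu}\omega$, where $\omega$ spans $H^{N,0}(X)$. The map $\mu\mapsto e^{-i_\mu}\omega$ is polynomial on the $h$-dimensional space $\mathfrak g^1=H^1(X,T_X)$. Up to a linear isomorphism, the Zariski closure of its image in projective space contains the completion of $Y_X$, and hence contains $Y_X$.
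\end{proof}

\subsection{Big monodromy}
Fix a complete family containing $X$, and let $V=H^N(X,\Q)_{\text{prim}}$. For $N=3$ this is all of $H^3(X,\Q)$. The spaces $H^{N,0}$ and $H^{N-1,1}$ are primitive, so $\dim V\geq2h+2$ and $Y_X\subset\PP(V_\C)$. Let $G$ be $Sp(V_\C)$ for odd $N$ and $SO(V_\C)$ for even $N$. We say that $X$ has \textsl{big monodromy} if $h\geq1$ and, for some complete family, the Zariski closure of the monodromy group on $V$ contains $G$.

Smooth hypersurfaces of degree $N+2$ in $\PP^{N+1}$ have big monodromy. For the family of all their equations, the Zariski closure of the monodromy contains $G$ \cite{Be}. A slice $M$ transverse to the $GL_{N+2}$-orbits is a complete family. Its monodromy has finite index in that of the whole family, since $GL_{N+2}\times M$ dominates the space of equations. Here and below we use that a dominant morphism of smooth connected varieties maps the fundamental group onto a subgroup of finite index.

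\begin{lemma}\label{lem.big}
If $X$ has big monodromy, then $Y_X$ spans $V_\C$ and its Zariski closure has dimension greater than $h$. No nonzero element of $\mathfrak{sl}(V_\C)$, viewed as a vector field on $\PP(V_\C)$, is tangent to $Y_X$.
\end{lemma}

\begin{proof}
Let $\mathfrak a\subset\mathfrak{sl}(V_\C)$ be the subalgebra of vector fields tangent to $Y_X$. The period map extends to an immersion of the universal cover of $M$. By analytic continuation, $\mathfrak a$ and the Zariski closure of $Y_X$ are stable under monodromy, and hence under $G$. The $G$-orbit of the point $H^{N,0}(X)$ is either $\PP(V_\C)$ or a smooth quadric hypersurface. It spans $V_\C$ and has dimension at least $2h>h$. This proves the first statement, and shows that $\mathfrak a$ does not contain $\text{Lie}\,G$.

If $N$ is even then $\dim V>4$. Otherwise the Hodge filtration on $V$ would satisfy $F^{N-1}=F^{N-2}$, and Griffiths transversality would make $F^{N-1}$ a proper nonzero flat subbundle. So $\text{Lie}\,G$ is simple in all cases. We have $\mathfrak{sl}(V_\C)=\text{Lie}\,G\oplus\mathfrak p$, where $\mathfrak p$ is an irreducible $G$-module not isomorphic to $\text{Lie}\,G$, and $0\neq[\mathfrak p,\mathfrak p]\subset\text{Lie}\,G$. Thus every nonzero $G$-stable subalgebra contains $\text{Lie}\,G$, and $\mathfrak a=0$.
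\end{proof}

\begin{thm}\label{thm.cy}
Let $X$ be a Calabi-Yau manifold of dimension $N\geq3$ with big monodromy.
\begin{enumerate}
\item $\cA(X)$ is not formal.
\item In any complete family, only finitely many fibres $X'$ satisfy $\cA(X')\simeq\cA(X)$.
\item If $X'$ is a Calabi-Yau manifold with $\cA(X')\simeq\cA(X)$, there is an embedding of rational Hodge structures
$$H^N(X,\Q)_{\rm prim}\to H^N(X',\Q).$$
For $N=3$ it is an isomorphism $H^3(X,\Q)\cong H^3(X',\Q)$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Proposition \ref{prop.period}(2) and Lemma \ref{lem.big}.

Let $X=X_m$ in a complete family over $M$ with big monodromy, and let $M'$ be the base of any complete family of $N$-folds. For $t\in M$ and $t'\in M'$ write $Y_t$ and $Y'_{t'}$ for the period germs, and $\cV_t$ and $\cV'_{t'}$ for their linear spans. These spans are the fibres of flat algebraic subbundles $\cV,\cV'$ of the de Rham bundles, namely those generated by $H^{N,0}$ under the Gauss-Manin connections. By Lemma \ref{lem.big}, $\cV$ is the primitive cohomology. Consider
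$$Z=\{(t,t',g)\mid g:\PP(\cV_t)\to\PP(\cV'_{t'})\text{ is a projective isomorphism},\ gY_t=Y'_{t'}\}.$$
The $r$-th infinitesimal neighborhood of the base point in $Y_t$ is computed from the first $r$ Gauss-Manin derivatives of a local generator of $H^{N,0}$, so it depends algebraically on $t$. The same holds for $Y'_{t'}$. The germs agree if and only if all these neighborhoods agree. Thus $Z$ is Zariski closed in the bundle of projective isomorphisms over $M\times M'$.

We claim that $Z\to M$ has finite fibres. Take a small holomorphic disc $\tau\mapsto(t,t'_\tau,g_\tau)$ in a fibre, and trivialize $\cV'$ near $t'_0$ by flat sections. Then the $Y'_{t'_\tau}$ are germs of a single submanifold, and all the $g_\tau$ carry $Y_t$ into this submanifold. Hence the vector field $g_\tau^{-1}\dot g_\tau$ is tangent to $Y_t$. It is zero by Lemma \ref{lem.big}. So $g_\tau$ is constant, and then so is $t'_\tau$, because the local period map is injective. The fibre is therefore an algebraic set of dimension zero. This proves the claim, and with Proposition \ref{prop.period}(1) it proves (2). It also shows that $\dim Z\leq h$.

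For (3), write $X'=X'_{m'}$ and let $g$ be given by Proposition \ref{prop.period}(1), restricted to $V_\C$. Trivialize the local systems near $m$ and $m'$. There is a local biholomorphism $\psi:(M,m)\to(M',m')$ with $gH^{N,0}(X_t)=H^{N,0}(X'_{\psi(t)})$. The points $(t,\psi(t),g)$ form an $h$-dimensional analytic germ in $Z$. Since $\dim Z\leq h$, a nonempty open part of this germ is open in the smooth locus $Z_0$ of an irreducible component of $Z$. The variety $Z_0$ dominates $M$. The tautological projective isomorphism over $Z_0$ is flat on that open part, and hence everywhere. Take a base point in that open part. The monodromy representations $\rho,\rho'$ of $\pi_1(Z_0)$ on $\cV,\cV'$ then satisfy
$$g\rho(\gamma)=c(\gamma)\rho'(\gamma)g$$
for a character $c$. The algebraic monodromy group of a smooth projective family has semisimple identity component \cite[4.2.9]{D}. So $\det\rho$ and $\det\rho'$ have finite order, and hence so does $c$. Replace $Z_0$ by a connected finite \'etale cover on which $c=1$. It still dominates $M$, so $V_\C$ remains irreducible under $\pi_1(Z_0)$.

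Let
$$J=\text{Hom}_{\pi_1(Z_0)}\big(V,H^N(X',\Q)\big).$$
Then $g\in J_\C$, and every nonzero element of $J_\C$ is injective. By the theorem of the fixed part \cite[4.1.2]{D}, $J$ is a weight zero Hodge substructure of the space of all homomorphisms at each point of $Z_0$. An element of type $(r,-r)$ with $r>0$ would kill $H^{N,0}$. So $J$ has type $(0,0)$. Restriction to $H^{N,0}$ now embeds $J_\C$ in the space of maps between two lines, and thus $\dim J=1$. After rescaling, $g$ is therefore rational, and it is a morphism of Hodge structures
\begin{equation}\label{eq.hs}
g:H^N(X_t,\Q)_{\text{prim}}\to H^N(X'_{\psi(t)},\Q)
\end{equation}
for $t$ in a nonempty open subset of a connected neighborhood of $m$. Preserving the Hodge filtration is a closed analytic condition, so this holds on the whole neighborhood, and in particular at $m$. Finally $b_N(X)=b_N(X')$ by Proposition \ref{prop.period}, so $g$ is bijective when $N=3$.
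\end{proof}

Voisin proved the following generic Torelli theorem for smooth hypersurfaces of degree $N+2$ in $\PP^{N+1}$, for $N=3$ in \cite{VoI} and for all sufficiently large $N$ in \cite{VoII}. We use the formulation in the introduction of \cite{VoII}. If one of two such hypersurfaces is very general, and their primitive rational Hodge structures of weight $N$ are isomorphic, then the hypersurfaces are isomorphic. The homotopy type of $\cA(X)$ controls a whole neighborhood of $X$ in moduli, and so for it no genericity is needed.

\begin{cor}\label{cor.torelli}
Let $X$ and $X'$ be smooth hypersurfaces of degree $N+2$ in $\PP^{N+1}$, where $N=3$ or $N$ is sufficiently large. Then $\cA(X)\simeq\cA(X')$ if and only if $X\cong X'$.
\end{cor}

\begin{proof}
An isomorphism of manifolds induces one of dg vertex algebras. Conversely, suppose that $\cA(X)\simeq\cA(X')$, and take complete families of hypersurfaces in the proof of Theorem \ref{thm.cy}. By Lemma \ref{lem.big} applied to $X'$, the image of \eqref{eq.hs} is the primitive cohomology. So Voisin's theorem gives $X_t\cong X'_{\psi(t)}$ for a dense set of $t$ near $m$. These isomorphisms are projective, since the hyperplane class generates the Picard group. Thus $t\mapsto X_t$ and $t\mapsto X'_{\psi(t)}$ define two holomorphic maps to the coarse moduli space of smooth hypersurfaces which agree on a dense set. That space is separated, so they agree at $m$, and $X\cong X'$.
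\end{proof}

\end{document}
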